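\documentclass[final,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,cite}

\newcommand{\Ff}{\mathbb{F}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\fr}[1]{\mathfrak{#1}}
\newcommand{\pbinom}[2]{{#1 \brack #2}_p}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\cp}{\operatorname{cp}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\begin{document}
\title{Quadratic entropy and subgroup growth\\ in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The quadratic entropy gives the growth rate of the number of subspaces of a finite vector space. We show that it also determines the subgroup growth of arithmetic groups in characteristic $p$. We first prove a maximum entropy principle for an arbitrary finite group $G$: up to bounded index, every subgroup lies in one of $|G|^{\varepsilon\log|G|+O(1)}$ abelian sections. We then bound these sections in congruence quotients, with the optimal exponent. Under a mild restriction on $p$, it follows that an arithmetic subgroup of a simply connected, absolutely almost simple group over a global function field has $n^{(1/8+o(1))\log_p n}$ congruence subgroups of index at most $n$. In contrast with characteristic zero, the constant does not depend on the group. The same formula holds for compact open subgroups over local fields. Consequently, the constant $1/8$ in Shalev's gap theorem for pro-$p$ groups is optimal for every prime, which answers a question of Mann.
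\end{abstract}

\section{Introduction}

\subsection{Counting subgroups of arithmetic groups}

This paper determines the rate of growth of the number $c_n(\Gamma)$ of congruence subgroups of index at most $n$ in an arithmetic group $\Gamma$ of positive characteristic. The basic example is $\Gamma=\SL_d(\Ff_q[t])$ with $d\geq3$, where every subgroup of finite index is a congruence subgroup.

In characteristic zero, Lubotzky \cite{lub} proved that $\log c_n(\Gamma)$ has order $(\log n)^2/\log\log n$. The limit of the ratio was found by Goldfeld, Lubotzky and Pyber \cite{glp} and by Lubotzky and Nikolov \cite{ln}, in some cases under the generalized Riemann hypothesis. It depends on the root system.

In characteristic $p$, the bounds in \cite{lub} placed $\log c_n(\Gamma)$ between multiples of $(\log n)^2$ and $(\log n)^3$. Ab\'ert, Nikolov and Szegedy \cite{ans} showed that $(\log n)^2$ is the correct order; see \cite{gol} for nonsplit groups and \cite{ckr} for improved local constants. These works leave open the existence and the value of
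\begin{equation}\label{eq:limit}
\lim_n \frac{\log_p c_n(\Gamma)}{(\log_p n)^2}.
\end{equation}

There is a local form of the problem. Write $s_n(G)$ for the number of open subgroups of index at most $n$. Shalev \cite{sha} proved that a pro-$p$ group is $p$-adic analytic if $s_n(G)\leq n^{c\log_pn}$ for some $c<1/8$ and all large $n$. Mann \cite{mann} asked for the supremum of the constants $c$ with this property; see also \cite[Ch.~4]{ls}. The best published upper bound known to us is $1/2$, obtained by Barnea and Guralnick \cite{bg} from $\SL_2(\Ff_p[[t]])$ for odd $p$.\footnote{We have an unverified recollection of unpublished work by Barnea, Klopsch and Schlage-Puchta on this question for the Nottingham group. That group is not treated here.}

Our main result is Theorem~\ref{thm:main}. Informally, it says:

\smallskip
\textit{Let $\bG$ be a simply connected, absolutely almost simple group in characteristic $p$. Suppose that $p$ is very good for $\bG$, and that $p>3$ if $\bG$ is not split. Then the limit \eqref{eq:limit} exists and equals $1/8$ for the infinite arithmetic subgroups of $\bG$. Over a local field, every compact open subgroup $G$ satisfies}
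\[
s_n(G)=n^{(1/8+o(1))\log_pn}.
\]

The hypothesis holds for all types when $p>5$, provided that $p\nmid d$ in type $A_{d-1}$. For $\SL_d$ it is simply $p\nmid d$, and Section~\ref{sec:remarks} shows that it cannot be dropped. The theorem implies that the answer to Mann's question is $1/8$ for every prime.

\subsection{A maximum entropy principle for subgroups}

We phrase our count in the language of Vigneaux's treatment of subspaces as messages \cite{vig}. There, a subspace is generated by successive dilations, its type is its dimension, and the size of a type class is measured by the quadratic entropy $H_2(\mu)=1-\mu^2-(1-\mu)^2$. Under a constraint, the dominant type is the one that maximizes this entropy.

A group contains such type classes, because each elementary abelian section contributes all of its subspaces. This is how the lower bounds in \cite{sha,lub} arise. The earlier upper bounds count chains of maximal subgroups instead, and they lose a constant factor in the exponent. We prove in Theorem~\ref{thm:cover} that a small family of abelian sections accounts for \emph{all} the subgroups of any finite group, up to bounded index. The count therefore becomes an entropy maximization, as in Table~\ref{table}.

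\begin{table}[!t]
\caption{The counting of subspaces and the counting of subgroups.}
\label{table}
\centering
\renewcommand{\arraystretch}{1.5}
\begin{tabular}{|c|c|c|}
\hline
\textbf{Concept} & \textbf{Subspaces of $\Ff_p^D$} & \textbf{Subgroups of $G$}\\ \hline
Type & Codimension $x$ & An abelian section and an index $p^x$ in it\\ \hline
Number of types & $D+1$ & $|G|^{\varepsilon\log|G|+O(1)}$\\ \hline
Size of a type class & $\pbinom Dx\asymp p^{D^2H_2(x/D)/2}$ & At most $\pbinom Dx$, for a section of order $p^D$\\ \hline
\end{tabular}
\end{table}

The constraint in the maximization is a bound for the abelianization of a subgroup $N$. We show that its $p$-part is essentially no larger than the index of $N$. For a fixed local field, this comes from an inequality in a loop algebra. For arithmetic groups the constant must be uniform in the residue field, so we also have to account for elements of order prime to $p$.

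Several ingredients are borrowed. The use of a subgroup with few generators to control commutators goes back to Sims \cite{sims}, and the greedy construction of a small family of containers to Kleitman and Winston \cite{kw}. Graded Lie rings were applied to subgroup growth in \cite{lsh,ans}, and the rank argument in Proposition~\ref{prop:uniform}(1) follows \cite{ans}. The degeneration of subspaces by Borel's fixed point theorem is used in \cite{dkk}. The theorem of Larsen and Pink plays a similar role in \cite{ln} and here.

\subsection{Notation}

The prime $p$ is fixed, and $k$ is an algebraic closure of $\Ff_p$. Logarithms without a base are binary. Subgroups of profinite groups are closed, and $N'$ is the closed commutator subgroup of $N$. We write $a_p$ for the $p$-part of an integer $a$, and a $p'$-group is a group of order prime to $p$. An \emph{abelian section} of $G$ is a pair $B\trianglelefteq A\leq G$ with $A/B$ abelian. In a Lie ring, $[A,B]$ is the additive span of the brackets. The fixed points of $Q$ in $A$ are denoted by $A^Q$.

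\section{Dilations and the $q$-binomial coefficients}

The Gaussian coefficient $\pbinom Dx$ counts the subspaces of codimension $x$ in $\Ff_p^D$. Its product formula gives
\begin{equation}\label{eq:gauss}
p^{x(D-x)}\leq\pbinom Dx\leq4p^{x(D-x)}.
\end{equation}
The dilations of \cite{vig} have an analogue in any finite $p$-group, which appears in the proof of the following classical bound.

\begin{lemma}\label{lem:dil}
A group $P$ of order $p^D$ has at most $\pbinom Dx$ subgroups of index $p^x$.
\end{lemma}
\begin{IEEEproof}
Fix a composition series $1=P_0<\dots<P_D=P$ and elements $g_i\in P_i\smallsetminus P_{i-1}$. For $L$ of index $p^x$, put $L_i=L\cap P_i$. There are $x$ indices with $L_i=L_{i-1}$, which we call gaps. At any other index, $L_i$ is generated by $L_{i-1}$ and one coset of $L_{i-1}$ contained in $g_iP_{i-1}$. There are $p^j$ such cosets, where $j$ is the number of earlier gaps. Multiplying these numbers and summing over the positions of the gaps, we get an upper bound that depends only on $D$ and $x$. It is attained for $P=\Ff_p^D$, because then all the choices are possible and give distinct subspaces.
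\end{IEEEproof}

In our application, the section will lie at index about $p^D$, so its subspaces of codimension $x$ will have total index about $p^{D+x}$. The constant $1/8$ comes from the identity
\begin{equation}\label{eq:eighth}
\frac{D^2}{2}H_2\Big(\frac xD\Big)=x(D-x)=\frac{(D+x)^2-(D-3x)^2}{8}.
\end{equation}

\section{Abelian sections of a finite group}

This section concerns arbitrary finite groups. We recall two structure theorems, prove a lemma on commuting probability, and deduce the maximum entropy principle.

\subsection{Close subgroups}

\begin{definition}
Two subgroups $H,L$ are \emph{$C$-close} if $H\cap L$ has index at most $C$ in both.
\end{definition}

Closeness is transitive, with the constants multiplied. A subgroup $L$ of a finite group $G$ has at most $\log|G|$ generators. Counting its actions on at most $C$ points shows that it has $|G|^{O_C(1)}$ subgroups of index at most $C$. An overgroup of index at most $C$ is obtained by adjoining at most $\log C$ elements. Hence
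\begin{equation}\label{eq:close}
\#\{H\leq G: H\text{ is $C$-close to }L\}\leq|G|^{O_C(1)}.
\end{equation}

For $Y\leq X$, let $\cp(Y,X)$ be the probability that independent uniform elements of $Y$ and $X$ commute. We use the following results on finite groups.
\begin{itemize}
\item \emph{Bergman and Lenstra} \cite{bl}. If $D\leq H$ and $|D:D\cap D^x|\leq\kappa$ for all $x\in H$, then $D$ is $C$-close to a normal subgroup of $H$, where $C$ depends only on $\kappa$.
\item \emph{Detomi and Shumyatsky} \cite{ds}, extending a theorem of P.~M.~Neumann. If $\cp(Y,X)\geq\delta>0$, there are $X_0\trianglelefteq X$ and $Y_0\leq Y$ such that $|X:X_0|$, $|Y:Y_0|$ and $|[X_0,Y_0]|$ are bounded in terms of $\delta$.
\end{itemize}

\begin{lemma}\label{lem:cp}
Let $\kappa\geq2$ be an integer. Suppose that, for every $j$, each $j$-generated subgroup of the finite group $X$ has order at most $\kappa^j$. Then $\cp(X,X)$ is at least a positive constant that depends only on $\kappa$.
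\end{lemma}
\begin{IEEEproof}
Set $M=\kappa^4+1$. Let $x_1,\dots,x_{2M}$ be independent uniform elements, and put $X_j=\langle x_1,\dots,x_j\rangle$. The product of the $M$ indices $|X_{j+1}:X_j|$ with $M\leq j<2M$ is at most $\kappa^{2M}$. So at least half of them are at most $\kappa^4$. It follows that, for some fixed $j$ in this range, the event $|X_{j+1}:X_j|\leq\kappa^4$ has probability at least $1/2$.

Write $y=x_{j+1}$. On this event, two of the elements $x_1^y,\dots,x_j^y$ lie in the same right coset of $X_j$. Thus $(x_ax_b^{-1})^y\in X_j$ for some $a<b\leq j$. Given $x_1,\dots,x_j$, the element $(x_ax_b^{-1})^y$ is uniform in its conjugacy class, and $|X_j|\leq\kappa^j$. Since $x_ax_b^{-1}$ is uniform in $X$,
\[
\frac12\leq\sum_{a<b}\mathbb E\,\frac{\kappa^j}{|(x_ax_b^{-1})^X|}=\binom j2\kappa^j\cp(X,X).
\]
The lemma follows because $j<2M$.
\end{IEEEproof}

\subsection{Maximum entropy principle}

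\begin{theorem}\label{thm:cover}
For every $\varepsilon>0$ there is a constant $C$ with the following property. Every finite group $G$ has a family $\mathcal F$ of at most $|G|^{\varepsilon\log|G|+C}$ abelian sections such that each subgroup of $G$ is $C$-close to a subgroup $L$ with $B\leq L\leq A$ for some $A/B\in\mathcal F$.
\end{theorem}
\begin{IEEEproof}
Fix an integer $\kappa\geq2$ with $2/\log\kappa\leq\varepsilon$. In this proof, ``bounded'' and ``close'' refer to constants that depend only on $\kappa$. We attach a section to each $H\leq G$ and count the possible results.

\emph{Step 1.} Choose a tuple $(y_1,\dots,y_s)$ in $H$ that maximizes $|\langle y_1,\dots,y_s\rangle|\,\kappa^{-s}$, and let $D$ be the subgroup it generates. Comparison with the empty tuple gives $s\leq\log_\kappa|G|$. So there are at most $|G|^{\log_\kappa|G|}$ possibilities for $D$. Comparison with longer tuples gives
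\begin{equation}\label{eq:sat}
|\langle D,x_1,\dots,x_j\rangle:D|\leq\kappa^j\qquad(x_1,\dots,x_j\in H).
\end{equation}
In particular, $|D:D\cap D^x|=|D^x:D\cap D^x|\leq\kappa$ for all $x\in H$. By the theorem of Bergman and Lenstra, $D$ is close to some $D_0\trianglelefteq H$.

\emph{Step 2.} By \eqref{eq:sat}, a $j$-generated subgroup of $X=H/D_0$ has order at most $\kappa^j|D:D\cap D_0|$. Lemma~\ref{lem:cp}, with the constant $\kappa|D:D\cap D_0|$, bounds $\cp(X,X)$ from below. Apply the theorem of Detomi and Shumyatsky with $Y=X$, and intersect the two subgroups that it provides. The result is a subgroup $X_1$ of bounded index such that $X_1'$ has bounded order.

Let $H_1$ and $E$ be the preimages of $X_1$ and $X_1'$ in $H$. Then $|H:H_1|$ is bounded, $H_1/E$ is abelian, and $E$ is close to $D$. By \eqref{eq:close}, there are $|G|^{O(1)}$ possibilities for $E$ once $D$ is given.

\emph{Step 3.} Consider the abelian subgroup $Y=H_1/E$ of $\bar G=N_G(E)/E$. Choose $(a_1,\dots,a_u)$ in $Y$ to maximize $|\bar G:Z|\,\kappa^{-u}$, where $Z=C_{\bar G}(a_1,\dots,a_u)$. Again $u\leq\log_\kappa|G|$, so there are at most $|G|^{\log_\kappa|G|}$ possibilities for $Z$ once $E$ is given. We have $Y\leq Z$. By maximality, every element of $Y$ has at most $\kappa$ conjugates in $Z$, and hence $\cp(Y,Z)\geq1/\kappa$.

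The theorem of Detomi and Shumyatsky now gives $Z_0\trianglelefteq Z$ and $Y_0\leq Y$, both of bounded index, such that $W=[Z_0,Y_0]$ has bounded order. Note that $W\trianglelefteq Z_0$. By \eqref{eq:close}, there are $|G|^{O(1)}$ possibilities for $(Z_0,W)$ once $Z$ is given.

Let $B$ be the preimage of $W$ in $N_G(E)$, and let $A$ be the preimage of the center of $Z_0/W$. The abelian section $A/B$ depends only on $(E,Z_0,W)$. Thus at most $|G|^{2\log_\kappa|G|+O(1)}$ sections arise.

Finally, let $L$ be the preimage of $(Y_0\cap Z_0)W$. Since $Y_0\cap Z_0$ is central in $Z_0$ modulo $W$, we have $B\leq L\leq A$. The preimage of $Y_0\cap Z_0$ has bounded index in both $L$ and $H$, so these subgroups are close.
\end{IEEEproof}

Let $\sigma_n(G)$ be the maximum, over $N\leq G$, of the number of subgroups $L$ such that $N'\leq L\leq N$ and $|G:L|\leq n$. Theorem~\ref{thm:cover} and \eqref{eq:close} give the following.

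\begin{corollary}\label{cor:maxent}
For every $\varepsilon>0$ there is $C$ such that, for all finite groups $G$ and all $n\geq1$,
\[
\sigma_n(G)\leq s_n(G)\leq|G|^{\varepsilon\log|G|+C}\,\sigma_{Cn}(G).
\]
\end{corollary}

\section{Commutators in loop algebras}

To apply Corollary~\ref{cor:maxent}, we need lower bounds for commutator subgroups. Here we prove the linear version, first for lattices that are stable under a torus. We then show how to reduce arbitrary subspaces to that case.

\subsection{Very good primes}

Let $\Phi$ be an irreducible root system of rank $r$, with positive roots $\Phi^+$. The prime $p$ is \emph{very good} for $\Phi$ if $p\nmid r+1$ in type $A_r$; $p>2$ in types $B$, $C$, $D$; $p>3$ in types $G_2$, $F_4$, $E_6$, $E_7$; and $p>5$ in type $E_8$. We assume this from now on.

Let $\fr g=\fr t\oplus\bigoplus_\alpha ke_\alpha$ be the Lie algebra of the simply connected group of type $\Phi$ over $k$, with maximal torus $T$. Put $m=\dim\fr g$ and $h_\alpha=[e_\alpha,e_{-\alpha}]$. We use the following standard consequences of the hypothesis \cite[I.4]{ss}.
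\begin{itemize}
\item If $\alpha+\beta$ is a root, then $[e_\alpha,e_\beta]\neq0$.
\item If $r$ roots are linearly independent over $\mathbb Q$, they form a basis of $\fr t^*$, and the corresponding $h_\alpha$ form a basis of $\fr t$.
\end{itemize}
In particular, $[\fr g,\fr g]=\fr g$.

\subsection{An inequality for lattices}

Let $\Psi=-\Psi$ be a closed subsystem of $\Phi$, possibly empty. Set
\[
\fr l=\fr t\oplus\bigoplus_{\alpha\in\Psi}ke_\alpha,\qquad\nu=|\Phi^+\smallsetminus\Psi|,\qquad z=r-\operatorname{rank}\Psi.
\]
For a subspace $A$ of $\fr g[t]$, let $c(A)$ be its codimension, and let $c_{\fr l}(A)$ be the codimension of $A\cap\fr l[t]$ in $\fr l[t]$.

\begin{proposition}\label{prop:lattice}
Let $A$ be a $T$-stable $k[t]$-submodule of $\bigoplus_{\alpha\in\Phi^+}ke_\alpha\oplus t\fr g[t]$ that contains $t^\ell\fr g[t]$ for some $\ell$. Then
\[
c_{\fr l}([A,A])-c_{\fr l}(A)\leq c(A)-\nu-z.
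\]
For $\Psi=\Phi$, this reads $c([A,A])\leq2c(A)$.
\end{proposition}
\begin{IEEEproof}
Write $A=A_{\fr t}\oplus\bigoplus_\alpha t^{a_\alpha}k[t]e_\alpha$. Let $\tau$ be the codimension of $A_{\fr t}$ in $\fr t[t]$, and define $b_\alpha$ by $\alpha(A_{\fr t})=t^{b_\alpha}k[t]$. The hypothesis gives $b_\alpha\geq1$ and $a_\alpha+a_{-\alpha}\geq1$. Define $a'_\alpha$ and $\tau'$ in the same way for $[A,A]$. Then
\begin{equation}\label{eq:roots}
a'_\gamma\leq a_\gamma+b_\gamma,\qquad a'_{\alpha+\beta}\leq a_\alpha+a_\beta,
\end{equation}
and $[A,A]$ contains $t^{a_\alpha+a_{-\alpha}}h_\alpha$.

Fix positive roots $\beta_1,\dots,\beta_z$ that form a basis of $\mathbb Q\Phi/\mathbb Q\Psi$, and put $u=\sum_i(a_{\beta_i}+a_{-\beta_i})$. Let $\Delta\subset\Psi$ be a basis of $\mathbb Q\Psi$. Together with the $\beta_i$, it gives a basis of $\fr t^*$ and a basis of $\fr t$. Therefore
\begin{equation}\label{eq:bases}
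\sum_{\gamma\in\Delta}b_\gamma\leq\tau-z,\qquad\tau'\leq u+\sum_{\gamma\in\Delta}(a_\gamma+a_{-\gamma}).
\end{equation}

We average these inequalities with weights taken from the \emph{complex} semisimple Lie algebra of type $\Psi$. In the next sums, all roots belong to $\Psi$. Let $w_\gamma=(\gamma,\gamma)$, for the inner product induced by its Killing form. By the definition of this form, $\sum_\gamma\gamma\otimes\gamma$ is the identity of $\mathbb R\Psi$. By the Cauchy--Binet formula, the Gram determinants of the bases $\Delta\subset\Psi$ define a probability law. Under this law, the probability that $\gamma\notin\Delta$ is $\det(1-\gamma\otimes\gamma)=1-w_\gamma$. Taking expectations in \eqref{eq:bases}, we obtain
\begin{equation}\label{eq:average}
\sum_\gamma w_\gamma b_\gamma\leq\tau-z,\qquad\tau'\leq u+2\sum_\gamma w_\gamma a_\gamma.
\end{equation}

Let $\eta_{\alpha\beta}$ be the real structure constants of the complex algebra in a Weyl basis, where opposite root vectors have Killing product $1$. They are zero unless $\alpha+\beta$ is a root. When $\alpha+\beta+\gamma=0$, the number $\eta_{\alpha\beta}^2$ is symmetric in the three roots. The Casimir operator acts as the identity in the adjoint representation. Evaluating it on a root vector, and then using the symmetry, gives
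\[
\sum_\beta\eta_{\gamma\beta}^2=1-2w_\gamma,\qquad\sum_{\alpha+\beta=\gamma}\eta_{\alpha\beta}^2=1-2w_\gamma,
\]
where the last sum is over ordered pairs. We can thus bound each $a'_\gamma$ by a convex combination of the inequalities \eqref{eq:roots}:
\begin{align*}
\sum_\gamma a'_\gamma&\leq\sum_\gamma2w_\gamma(a_\gamma+b_\gamma)+\sum_{\alpha,\beta}\eta_{\alpha\beta}^2(a_\alpha+a_\beta)\\
&=2\sum_\gamma a_\gamma-2\sum_\gamma w_\gamma a_\gamma+2\sum_\gamma w_\gamma b_\gamma.
\end{align*}
With \eqref{eq:average}, this yields $c_{\fr l}([A,A])\leq2c_{\fr l}(A)-2z+u$.

Each of the $\nu-z$ pairs of opposite roots outside $\Psi\cup\{\pm\beta_i\}$ contributes at least $1$ to $c(A)$. So $c(A)\geq c_{\fr l}(A)+u+\nu-z$, and the proposition follows.
\end{IEEEproof}

\subsection{Degeneration}

\begin{lemma}\label{lem:degen}
Let $\mathcal R$ be a finite product of copies of $k[t]$, and let $\fr a$ be a Lie $\mathcal R$-algebra that is finitely generated as a module. Let a torus $\mathcal T$ act rationally on $\fr a$ by $\mathcal R$-linear automorphisms, and let $Q\leq\mathcal T$ be finite. Suppose that $A$ is a $Q$-stable $k$-subspace, and that both $A$ and $[A,A]$ contain $t^\ell\fr a$. Then there is a $\mathcal T$-stable $\mathcal R$-submodule $A_0\supset t^\ell\fr a$ such that
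\[
\dim\fr a/A_0=\dim\fr a/A,\qquad\dim\fr a^Q/A_0^Q=\dim\fr a^Q/A^Q,\qquad\dim\fr a^Q/[A_0,A_0]^Q\geq\dim\fr a^Q/[A,A]^Q.
\]
\end{lemma}
\begin{IEEEproof}
The connected abelian algebraic group $(\mathcal R/t^\ell)^\times\times\mathcal T$ acts on pairs of subspaces of $\fr a/t^\ell\fr a$ by $(u,g)(V,W)=(ugV,u^2gW)$. By Borel's fixed point theorem, the closure of the orbit of $(A,[A,A])$ in the product of Grassmannians contains a fixed point $(A_0,B_0)$.

The condition $[V,V]\subset W$ and the $Q$-stability of $V$ and $W$ are closed conditions that hold on the orbit. They therefore hold at $(A_0,B_0)$. The dimension of each $Q$-eigenspace of $V$ or $W$ can only increase in the limit. As their sum is constant, these dimensions do not change. Finally, $A_0$ is a submodule because $\mathcal R/t^\ell$ is spanned by its units.
\end{IEEEproof}

\section{Compact groups over local fields}

We now bound the abelianizations of open subgroups. The first subsection allows the constants to depend on the group. The second gives uniform constants, which we need at all but finitely many places of a global field.

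\begin{definition}
A simply connected, absolutely almost simple group $\bG$ over a local or global field of characteristic $p$ is \emph{admissible} if $p$ is very good for its absolute root system $\Phi$, and either $p>3$ or $\bG$ is split.
\end{definition}

If a profinite group has a filtration $(J_i)$ by open normal subgroups with trivial intersection and $[J_i,J_j]\leq J_{i+j}$, we write $\gr S=\bigoplus_i(S\cap J_i)J_{i+1}/J_{i+1}$ for a subgroup $S$. This operation preserves finite indices, and $\gr S'\supset[\gr S,\gr S]$.

\subsection{A fixed local field}

Let $\bG$ be admissible over a local field $F$ with residue field $\Ff_q$, and let $G\leq\bG(F)$ be compact and open. The group $\bG$ splits over a tamely ramified extension. Indeed, it is quasi-split over an unramified one, and the symmetry group of its Dynkin diagram has order dividing $6$.

The group $G$ fixes the barycenter of a facet of the Bruhat--Tits building. Consider the Moy--Prasad filtrations at this point, with depths rescaled to be integers. Let $(J_i)_{i\geq1}$ be the filtration of the group, and let $\fr L=\bigoplus_{i\in\mathbb Z}\fr L_i$ be the graded algebra associated with the filtration of $\Lie\bG(F)$. We use the following standard facts, the second of which expresses compatibility with tame base change; see \cite{mp}, \cite[Sec.~1]{adler} and \cite{kp}.
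\begin{itemize}
\item The $J_i$ are open pro-$p$ groups normalized by $G$. They have trivial intersection and satisfy $[J_i,J_j]\leq J_{i+j}$. Their graded Lie ring is $\bigoplus_{i\geq1}\fr L_i$.
\item $\fr L$ is a graded Lie algebra over $\Ff_q[t^{\pm1}]$ with finite components, where $t$ has some degree $h>0$. For some $e\geq1$, extension of scalars along $t=s^e$ gives $\fr L\otimes k[s^{\pm1}]\cong\fr g[s^{\pm1}]$.
\end{itemize}
Choose $i_0$ so large that $J:=J_{i_0}\leq G$ and that $\fr j:=\bigoplus_{i\geq i_0}\fr L_i$ satisfies $\fr j\otimes_{\Ff_q[t]}k[s]\subset s\fr g[s]$. The last subalgebra contains $s^a\fr g[s]$ for some $a$. Note that $\log|G:J_\ell|=O(\ell)$ for $\ell\geq i_0$.

\begin{proposition}\label{prop:fixed}
There is a constant $C$, depending on $G$, such that every open subgroup $N$ of index $n$ satisfies:
\begin{enumerate}
\item $N'\supset J_\ell$ for some $i_0\leq\ell\leq C\log2n$;
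\item $|N:N'|\leq Cn$.
\end{enumerate}
\end{proposition}
\begin{IEEEproof}
Let $A=\gr(N\cap J)\subset\fr j$. It has index at most $n$, so it contains $\fr L_i$ for all but at most $\log_pn$ indices $i\geq i_0$.

The algebra $\fr L$ is perfect, because $\fr g$ is. Moreover, $[\fr L_i,\fr L_{\ell-i}]$ depends only on $\ell$ and on $i$ modulo $h$. Hence $\fr L_\ell$ is the sum of these spaces over any $h$ consecutive values of $i$. If $\ell\geq2i_0+h(2\log_pn+2)$, we can choose these values so that all the spaces $\fr L_i$ and $\fr L_{\ell-i}$ involved lie in $A$. Thus $[A,A]\supset\fr L_\ell$ for all such $\ell$, which proves (1).

We have $|N:N'|\leq|G:J|\,|A:[A,A]|$. For (2), it therefore suffices to prove
\begin{equation}\label{eq:twice}
\codim_{\fr j}[A,A]\leq2\codim_{\fr j}A+O(1),
\end{equation}
with dimensions taken over $\Ff_p$. Extend scalars from $\Ff_p$ to $k$. Then $\fr j$ becomes a product of Lie $k[t]$-algebras, one for each embedding of $\Ff_q$ in $k$, and each has the form described above. By Lemma~\ref{lem:degen} with $\mathcal T=1$, we may suppose that $A$ is a product of $k[t]$-submodules, and treat the factors separately.

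Tensoring with $k[s]$ commutes with brackets and multiplies codimensions by $e$. Measuring these codimensions in $\fr g[s]$ then changes them by a constant. A second application of Lemma~\ref{lem:degen}, with $\fr a=s\fr g[s]$, $\mathcal T=T$ and $Q=1$, makes $A$ stable under $T$. Now \eqref{eq:twice} follows from Proposition~\ref{prop:lattice} with $\Psi=\Phi$.
\end{IEEEproof}

\subsection{Uniform estimates}

The factor $|G:J|$ lost in the previous proof is too large when the residue field varies. The next lemma lets us recover it.

\begin{lemma}\label{lem:linear}
For all $d,e\geq1$ there is $C$ with the following property. Every finite subgroup of $\GL_d(k)$ has a subgroup $X$ of index at most $C$, with a Sylow $p$-subgroup $S\leq X$ and an abelian $p'$-subgroup $Q_0\leq N_X(S)$, such that $Q=\{g^e:g\in Q_0\}$ satisfies
\[
|X:S|\leq C\,|Q|\,|S:C_S(Q)|.
\]
\end{lemma}
\begin{IEEEproof}
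See Appendix~\ref{app}.
\end{IEEEproof}

In the next statement, $\bG$ is a simply connected group of absolute type $\Phi$ over $\Ff_q$, not necessarily split. We put $G=\bG(\Ff_q[[t]])$ and let $G(\ell)$ be the kernel of reduction modulo $t^\ell$, with $G(0)=G$.

\begin{proposition}\label{prop:uniform}
There are $q_0$ and $C$, depending only on $\Phi$ and $p$, such that for $q\geq q_0$ every open subgroup $N\leq G$ of index $n$ satisfies:
\begin{enumerate}
\item $N'\supset G(\ell)$ for some $\ell$ with $q^\ell\leq n^6$;
\item $|N:N'|_p\leq Cn$.
\end{enumerate}
\end{proposition}
\begin{IEEEproof}
Write $q=p^f$ and $\fr g_q=\Lie\bG(\Ff_q)$. Bars denote images in $\bar G=\bG(\Ff_q)$.

(1) For large $q$, the group $\bar G$ is perfect and acts irreducibly on $\fr g_q$ \cite{st}, and its proper subgroups have index at least $q/2$ \cite{lse}. Every $\Ff_p$-linear functional on $\fr g_q$ is the trace of a unique $\Ff_q$-linear one, so no nonzero functional is fixed by $\bar G$. It follows that $G'=G$, which settles the case $n=1$.

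Suppose that $n\geq2$. Let $V_i\subset\fr g_q$ be the image of $N\cap G(i)$ in $G(i)/G(i+1)$, and let $c_i$ be its codimension over $\Ff_p$. Then $\sum_{i\geq1}c_i\leq\log_pn$.

We claim that $q\leq2n$. This is clear if $\bar N\neq\bar G$. Otherwise, some $V_i$ is proper and $\bar G$-stable. Its annihilator has at most $n$ elements. The stabilizer of a nonzero one is then a proper subgroup of $\bar G$ of index at most $n$, and the claim follows.

If $\varphi\neq0$ is an $\Ff_p$-linear functional, the form $\varphi([x,y])$ is the trace of a nonzero $\Ff_q$-bilinear form, so its rank is at least $f$. If it vanishes on $V_i\times V_j$, its rank is at most $c_i+c_j$. Hence $[V_i,V_j]=\fr g_q$ whenever $c_i+c_j<f$. By averaging, there is such a pair with $i+j=\ell$ as soon as $(\ell-1)f>2\log_pn$. Thus $N'\supset G(\ell)$ for $\ell=\lfloor2\log_qn\rfloor+2$, and $q^\ell\leq q^2n^2\leq n^6$.

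(2) Apply Lemma~\ref{lem:linear} to $\bar N$, with $e$ the order of the Weyl group of $\Phi$. It suffices to prove the estimate for a subgroup of bounded index in $N$, so we may suppose that $\bar N=X$. Let $\bar S$, $Q_0$ and $Q$ be given by the lemma, and let $S$ be the preimage of $\bar S$ in $N$. It is a Sylow pro-$p$ subgroup of $N$.

By the theorem of Borel and Tits \cite{bt}, there is a parabolic $\Ff_q$-subgroup $\mathbf P=\mathbf U\rtimes\mathbf M$ that contains $N_{\bar G}(\bar S)$ and whose unipotent radical $\mathbf U$ contains $\bar S$. Identify $Q_0$ with its image in $\mathbf M(\Ff_q)$. A finite abelian group of semisimple elements normalizes a maximal torus \cite[II.5.16]{ss}. By the choice of $e$, the group $Q$ therefore lies in a maximal torus $T$ of $\mathbf M_k$.

Choose $\Phi^+$ to contain the roots of $\mathbf U$, and let $\Psi$ be the set of roots that are trivial on $Q$. Then $\fr g^Q=\fr l$, in the notation of Proposition~\ref{prop:lattice}.

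We first bound $|N:S|$. The center of the connected centralizer of $Q$ is $\bigcap_{\alpha\in\Psi}\ker\alpha\subset T$. It is defined over $\Ff_q$, contains $Q$, has dimension $z$, and has boundedly many components. A torus of dimension $z$ has at most $(q+1)^z$ rational points, so $|Q|=O(q^z)$. By coprime action on the root filtration of $\mathbf U$,
\[
|\bar S:C_{\bar S}(Q)|\leq|\mathbf U(\Ff_q):C_{\mathbf U(\Ff_q)}(Q)|\leq q^\nu.
\]
Lemma~\ref{lem:linear} now gives
\begin{equation}\label{eq:NS}
|N:S|=|\bar N:\bar S|=O(q^{\nu+z}).
\end{equation}

Next, let $J$ be the preimage of $\mathbf U(\Ff_q)$ in $G$, with its Moy--Prasad filtration.\footnote{Explicitly, let $\operatorname{ht}\alpha$ be the sum of the coefficients in $\alpha$ of the simple roots outside $\mathbf M$, and let $h=1+\max\operatorname{ht}$. The element $t^ae_\alpha$ has degree $ah+\operatorname{ht}\alpha$, and $t^a\fr t$ has degree $ah$.} Its graded Lie ring is
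\[
\fr j=\Lie\mathbf U(\Ff_q)\oplus t\fr g_q[t].
\]
The preimage of $\mathbf P(\Ff_q)$ acts on $\fr j$ through the adjoint action of $\mathbf M(\Ff_q)$. Put $A=\gr S$ and $B=\gr(S\cap N')$. Both are $Q$-stable, $B\supset[A,A]$, and $Q$ acts trivially on $A/B$ because it lifts to elements of $N$. As $Q$ is a $p'$-group,
\begin{equation}\label{eq:AB}
|N:N'|_p=|S:S\cap N'|=|A:B|=|A^Q:B^Q|\leq|A^Q:[A,A]^Q|.
\end{equation}

Extend scalars from $\Ff_p$ to $k$. Then $\fr j$ becomes a product of $f$ Galois conjugate algebras. Each is contained in the corresponding $\bigoplus_{\alpha>0}ke_\alpha\oplus t\fr g[t]$, and all have the same values of $\nu$ and $z$. Apply Lemma~\ref{lem:degen}, taking for $\mathcal T$ the product of the $f$ conjugates of $T$. Then apply Proposition~\ref{prop:lattice} in each factor and add the results. We obtain
\begin{equation}\label{eq:AQ}
|A^Q:[A,A]^Q|\leq|\fr g_q[t]:A|\,q^{-\nu-z}.
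\end{equation}
Finally, $|\bar G|\geq2^{-r}q^m$, so
\[
|\fr g_q[t]:A|=q^{m-\dim\mathbf U}|J:S|\leq2^r|G:S|=2^rn\,|N:S|.
\]
Together with \eqref{eq:NS}, \eqref{eq:AB} and \eqref{eq:AQ}, this proves (2).
\end{IEEEproof}

\section{Subgroup growth}

We combine the maximum entropy principle with the local estimates to prove the main theorem. The last subsection applies it to subgroups of finite index and to pro-$p$ groups.

\subsection{Congruence subgroups}

Let $K$ be a global field of characteristic $p$, and let $\bG\subset\GL_d$ be admissible over $K$. Let $\Sigma$ be a finite set of places such that $\prod_{v\in\Sigma}\bG(K_v)$ is not compact, and let $\mathcal O$ be the ring of $\Sigma$-integers. A \emph{congruence subgroup} of $\Gamma=\bG(K)\cap\GL_d(\mathcal O)$ is a subgroup that contains the kernel of reduction modulo a nonzero ideal.

\begin{theorem}\label{thm:main}
For every such $\Gamma$, and for every compact open subgroup $G$ of an admissible group over a local field of characteristic $p$,
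\[
\lim_n\frac{\log_pc_n(\Gamma)}{(\log_pn)^2}=\lim_n\frac{\log_ps_n(G)}{(\log_pn)^2}=\max_{0\leq\mu\leq1}\frac{H_2(\mu)}{2(1+\mu)^2}=\frac18.
\]
\end{theorem}
\begin{IEEEproof}
The last equality follows from \eqref{eq:eighth}. By strong approximation \cite{pra}, we have $c_n(\Gamma)=s_n(\prod_{v\notin\Sigma}G_v)$, where $G_v=\bG(K_v)\cap\GL_d(\mathcal O_v)$. Let $q_v$ be the order of the residue field at $v$. Outside a finite set $\mathcal V_0$ of places, $G_v$ is hyperspecial and $q_v\geq q_0$, so Proposition~\ref{prop:uniform} applies to it. Proposition~\ref{prop:fixed} applies to the places in $\mathcal V_0$.

We treat both cases at once by writing $G=\prod_vG_v$. In the local case there is one factor, and it belongs to $\mathcal V_0$. Put $\lambda=\log_pn$. Implied constants may depend on $G$.

\emph{Lower bound.} This part is the known construction. Fix $v$, write $q=q_v$, and identify $\mathcal O_v$ with $R=\Ff_q[[t]]$. The group $G_v$ has an open subgroup $(tR)^m$ whose multiplication is a formal group law over $R$. Put $U_a=(t^aR)^m$. The section $U_a/U_{2a}$ is elementary abelian of order $p^D=q^{ma}$, and $|G_v:U_a|=O(p^D)$. Take $x=\lfloor\lambda/4\rfloor$, and choose $a$ as large as possible subject to $|G_v:U_a|\,p^x\leq n$. Then $D=3\lambda/4+O(1)$, and
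\[
s_n(G)\geq\pbinom Dx\geq p^{\lambda^2/8-O(\lambda)}.
\]

\emph{Reduction to finite groups.} Let $H\leq G$ be open, of index at most $n$. It contains the product of all but finitely many factors. Order the remaining places, among which we include $\mathcal V_0$. Let $A_v$ and $B_v$ be the projections to $G_v$ of $H\cap\prod_{w\geq v}G_w$ and $H\cap\prod_{w\leq v}G_w$. Then
\begin{equation}\label{eq:chain}
\prod_v|G_v:A_v|=\prod_v|G_v:B_v|=|G:H|.
\end{equation}
A commutator of elements of these two intersections is supported at $v$. So $H$ contains $(A_v\cap B_v)'$ for every $v$, and $\prod_v|G_v:A_v\cap B_v|\leq n^2$. By the first parts of Propositions~\ref{prop:fixed} and~\ref{prop:uniform}, $H$ contains a normal subgroup
\[
\prod_{v\in\mathcal V_0}J_{v,\ell_v}\times\prod_{v\notin\mathcal V_0}G_v(\ell_v),
\]
where $\ell_v=O(\lambda)$ for $v\in\mathcal V_0$ and $\prod_{v\notin\mathcal V_0}q_v^{\ell_v}\leq n^{12}$.

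There are $n^{O(1)}$ such normal subgroups, since $K$ has $O(y)$ effective divisors of norm at most $y$. Each quotient $X=\prod_vX_v$ has order $n^{O(1)}$. Its number $\omega$ of nontrivial factors is $o(\lambda)$, uniformly, because only finitely many places have $q_v$ below any given bound. It remains to bound $s_n(X)$.

\emph{The constraint.} Let $N\leq X$. As in \eqref{eq:chain}, it has a normal series whose factors are subgroups $N_v\leq X_v$ with $\prod_v|X_v:N_v|=|X:N|$. Hence $N/N'$ has a series whose factors are quotients of the groups $N_v/N_v'$. The second parts of Propositions~\ref{prop:fixed} and~\ref{prop:uniform} give
\begin{equation}\label{eq:constraint}
D:=\log_p|N:N'|_p\leq\log_p|X:N|+O(\omega).
\end{equation}

The $p'$-subgroups of $X_v$ have boundedly many generators. For $v\in\mathcal V_0$ their order is bounded. For the other places they embed in $\GL_d(k)$, so by Jordan's theorem they have a diagonalizable subgroup of bounded index. Applying this to Sylow subgroups, we see that the $p'$-part of $N/N'$ has $O(\omega)$ generators. It therefore has at most $|X|^{O(\omega)}=p^{o(\lambda^2)}$ subgroups.

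\emph{Maximization.} Fix $\varepsilon>0$, and let $C$ be given by Corollary~\ref{cor:maxent}. A subgroup $L$ with $N'\leq L\leq N$ is determined by the $p$-part and the $p'$-part of $L/N'$. Suppose that $|X:L|\leq Cn$ and $|N:L|_p=p^x$. Then \eqref{eq:constraint} implies $D+x\leq\lambda+o(\lambda)$. By Lemma~\ref{lem:dil}, \eqref{eq:gauss} and \eqref{eq:eighth}, the number of possible $p$-parts for this value of $x$ is at most
\[
4p^{x(D-x)}\leq4p^{(D+x)^2/8}\leq p^{\lambda^2/8+o(\lambda^2)}.
\]
There are $O(\lambda)$ values of $x$, so $\log_p\sigma_{Cn}(X)\leq\lambda^2/8+o(\lambda^2)$. Apply Corollary~\ref{cor:maxent} and sum over the quotients $X$ to get
\[
\log_ps_n(G)\leq\Big(\frac18+O(\varepsilon)+o(1)\Big)\lambda^2.
\]
Since $\varepsilon$ is arbitrary, this matches the lower bound.
\end{IEEEproof}

\subsection{Two consequences}

\begin{corollary}
If $\Gamma$ is as in Theorem~\ref{thm:main} and its congruence kernel is finite, then $\Gamma$ has $n^{(1/8+o(1))\log_pn}$ subgroups of index at most $n$. This applies to $\SL_d(\Ff_q[t])$ whenever $d\geq3$ and $p\nmid d$.
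\end{corollary}
\begin{IEEEproof}
Suppose that $G_0$ is open of index $c$ in a profinite group $G$. A subgroup $H$ of index at most $n$ is a union of at most $c$ of the at most $cn$ cosets of $H\cap G_0$. Thus
\[
s_{n/c}(G_0)\leq s_n(G)\leq(cn)^cs_n(G_0),
\]
and the limit in Theorem~\ref{thm:main} is the same for $G$ and $G_0$. When the congruence kernel is finite, the profinite and congruence completions of $\Gamma$ have isomorphic open subgroups. The kernel is finite for split groups of rank at least two \cite{mat}.
\end{IEEEproof}

\begin{corollary}
For every prime $p$, there is a pro-$p$ group that is not $p$-adic analytic and has $s_n=n^{(1/8+o(1))\log_pn}$. Hence the constant $1/8$ in Shalev's theorem is optimal.
\end{corollary}
\begin{IEEEproof}
Apply Theorem~\ref{thm:main} to the first congruence subgroup of $\SL_2(\Ff_p[[t]])$ if $p$ is odd, and of $\SL_3(\Ff_2[[t]])$ if $p=2$. These groups are not $p$-adic analytic, because their subgroup growth is not polynomial.
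\end{IEEEproof}

\section{Further remarks}\label{sec:remarks}

Some restriction on $p$ is necessary. Suppose that $p$ is odd and divides $d$, and let $G=\SL_d(\Ff_q[[t]])$ and $m=d^2-1$. Modulo $t^{2pb}$, the scalar matrices $1+u$ with $t^{2b}\mid u$ have determinant $1$ and order dividing $p$. Together with $G(pb)$, they generate an elementary abelian section of order $q^{(mp+p-2)b}$, whose top group has index at most $q^{(mp-p+2)b}$. Put $\rho=(mp+p-2)/(mp-p+2)>1$. Counting subspaces as before gives
\[
\liminf_n\frac{\log_ps_n(G)}{(\log_pn)^2}\geq\max_\xi\xi\big(\rho(1-\xi)-\xi\big)=\frac{\rho^2}{4(1+\rho)}>\frac18.
\]
We have not determined the constant at the excluded primes. Nor does our proof give a useful error term, since the constant in Theorem~\ref{thm:cover} grows very quickly as $\varepsilon\to0$.

A related phenomenon occurs in the enumeration of abstract groups. Su and Xia \cite{sx} and Li and Qiao \cite{lq} recently proved that almost all groups of order $p^n$ have class two, so that Higman's construction from subspaces again gives the dominant contribution. Theorem~\ref{thm:cover} addresses a different question, the count of subgroups inside a given group, and does not use those results.

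\appendices
\section{Proof of Lemma \ref{lem:linear}}\label{app}

Here ``bounded'' means bounded in terms of $d$, $e$ and $p$. By the theorem of Larsen and Pink \cite[Th.~0.2]{lp}, the given group has normal subgroups $X_3\leq X_2\leq X$ with the following properties: $X$ has bounded index, $X_3$ is a $p$-group, $X_2/X_3$ is an abelian $p'$-group, and $X/X_2=\prod_iL_i$ is a product of finite simple groups of Lie type in characteristic $p$.

By Jordan's theorem, a finite $p'$-subgroup $E$ of $\GL_d(k)$ has an abelian subgroup $Q_0$ of bounded index, and $Q_0$ has at most $d$ generators. This has two consequences. First, the group $Q$ of $e$-th powers in $Q_0$ has index at most some $j=j(d,e)$ in $E$. Second, the elementary abelian $p'$-sections of $X$ have bounded rank. Since each $|L_i|$ is even and divisible by $3$ or $5$, the number of factors $L_i$ is bounded. Their Lie ranks are bounded too, as one sees from their Weyl groups.

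The group $X_3$ is the largest normal $p$-subgroup of $X$. So $X/X_3$ acts faithfully on the sum of the composition factors of $k^d$. It permutes the at most $d$ weight spaces of $X_2/X_3$, and the kernel of this permutation action centralizes $X_2/X_3$. Replacing $X$ by the preimage of this kernel, we may suppose that $X_2/X_3$ is central. At the cost of another bounded index, we discard the factors $L_i$ whose order is below a constant to be chosen.

Let $S$ be a Sylow $p$-subgroup of $X$. Its image in $X/X_2$ is $\prod_iU_i$, where $U_i$ is the unipotent radical of a Borel subgroup $B_i$ of $L_i$. Since $X_2/X_3$ is central, $S$ is the only Sylow $p$-subgroup of $SX_2$. So $N_X(S)$ is the preimage of $\prod_iB_i$, and the Bruhat decomposition gives
\begin{equation}\label{eq:bruhat}
|X:N_X(S)|=\prod_i|L_i:B_i|=O\Big(\prod_i|U_i|\Big).
\end{equation}
By the Schur--Zassenhaus theorem, $N_X(S)=S\rtimes E$ for a $p'$-group $E$. Choose $Q\leq Q_0\leq E$ as above. The image of $E$ in $X/X_2$ is a product of Cartan subgroups $H_i\leq B_i$. The image of $Q$ meets each $H_i$ in a subgroup of index at most $j$.

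We claim that such a subgroup has trivial centralizer in $U_i$ when $L_i$ is large. Write $L_i$ as the central quotient of $\mathbf L^\phi$, with $\mathbf L$ simply connected and $\phi$ a Steinberg endomorphism. Then $H_i$ is the image of $\mathbf T^\phi$ for a maximal torus $\mathbf T$. If the centralizer were nontrivial, unique factorization into root elements would give a root $\alpha$ that is trivial on a subgroup of index at most $j$ in $\mathbf T^\phi$. The character $j!\,\alpha$ would be trivial on $\mathbf T^\phi$, so it would equal $(\phi^*-1)\chi$ for a nonzero character $\chi$ of $\mathbf T$. But $\phi^*$ multiplies lengths by the field parameter of $L_i$, which tends to infinity with $|L_i|$ in bounded rank. This proves the claim and fixes the constant above.

It follows that $C_S(Q)\leq X_2$, and therefore $\prod_i|U_i|\leq|S:C_S(Q)|$. With \eqref{eq:bruhat}, we conclude that
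\[
|X:S|=|E|\,|X:N_X(S)|=O\big(|Q|\,|S:C_S(Q)|\big).
\]

\end{document}
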